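\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\vol{\mathop{\rm vol}}
\def\into{\hookrightarrow}

\begin{document}

\title[Dimension-free symplectic embeddings]{Dimension-free symplectic embeddings of ellipsoids and polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ekeland--Hofer capacities and the volume decide whether one ellipsoid embeds symplectically in another, up to a scaling factor that does not depend on the dimension. We also show that the dimensional constant in Guth's embedding theorem for polydisks can be replaced by an absolute one.
\end{abstract}

\maketitle

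\section{Introduction}

Let $E(a)$ and $P(a)$ be the open ellipsoid and the open polydisk in $\C^n$ whose coordinate disks have areas $a=(a_1,\dots,a_n)$, and write $\lambda E(a)=E(\lambda a)$ and $\lambda P(a)=P(\lambda a)$. We ask how large $\lambda$ must be for one such domain to embed symplectically in $\lambda$ times another, and we find the answer to within a factor that is the same for all $n$.

The classical obstructions are the volume, Gromov's nonsqueezing theorem \cite{gromov}, and the Ekeland--Hofer capacities \cite{eh}. The $k$-th capacity $c_k(a)$ of $E(a)$ is the $k$-th term in the nondecreasing list, with repetitions, of all positive integer multiples of the $a_i$. Cieliebak, Hofer, Latschev and Schlenk \cite[Problem 15]{chls} asked whether these invariants account for all obstructions to embedding one ellipsoid in another. McDuff \cite{mcduff1} showed that they do not, already for $n=2$, and she went on to solve the problem in that dimension \cite{mcduff2}. For $n\geq 3$, sharp results are available only for special families of ellipsoids; see for example \cite{bh,hk}.

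The strongest general result is due to Guth \cite{guth}, who extended work of Traynor \cite{traynor}. He proved that for each $n$ there is a constant $\Gamma_n$ such that $P(a)$ embeds in $\Gamma_nP(b)$ whenever volume and nonsqueezing allow $P(a)$ to embed in $P(b)$. Since $E(a)\subset P(a)\subset nE(a)$, the same holds for ellipsoids with the constant $n\Gamma_n$.

These constants grow with $n$, and for a reason. Guth uses the shortest side of a polydisk as a ``catalyst'' to shrink a second side at the expense of a third, and then repeats the operation. Hind and Kerman \cite{hk} showed that a single such step cannot in general be performed without doubling the catalyst, so the losses multiply. This leaves the question whether the classical obstructions give the right order of magnitude when $n$ is large, or whether new ones take over. A dimension-free estimate is known for the related comparison between the capacity and the volume of a convex body, by a theorem of Artstein-Avidan, Milman and Ostrover \cite{amo}.

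Our main result is that, up to an absolute constant, the question of \cite{chls} has a positive answer in all dimensions at once.

\begin{theorem}\label{ellipsoids}
There is a constant $C$, independent of $n$, with the following property. If $c_k(a)\leq c_k(b)$ for all $k$ and $\vol E(a)\leq\vol E(b)$, then $E(a)$ embeds symplectically in $CE(b)$.
\end{theorem}

For fixed $n$ only the first capacity matters, by Guth's theorem, but here the higher ones cannot be omitted. If $S\geq n\geq 2$, then $E(1,S,\dots,S)$ and $E(1,\dots,1,S^{n-1})$ have the same first capacity and the same volume, while their capacities $c_{n-1}$ are $n-1$ and $1$.

For polydisks no further hypothesis is needed: the optimal constants in Guth's theorem are bounded.

\begin{theorem}\label{polydisks}
There is a constant $C_1$, independent of $n$, with the following property. If $\min a\leq\min b$ and $\vol P(a)\leq\vol P(b)$, then $P(a)$ embeds symplectically in $C_1P(b)$.
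\end{theorem}

Either of the two polydisks may be replaced by a \emph{convex toric domain}. By this we mean a set
$$
X=\{z\in\C^n : (\pi|z_1|^2,\dots,\pi|z_n|^2)\in\Omega\},
$$
where $\Omega\subset\R_{\geq0}^n$ is nonempty, bounded, relatively open, convex, and stable under decreasing the coordinates. Let $w(X)$ be the least of the intercepts of $\Omega$ with the coordinate axes, and let $\square(X)=\sup\{t:(t,\dots,t)\in\Omega\}$.

\begin{corollary}\label{toric}
There is a constant $C'$, independent of $n$, such that for every convex toric domain $X\subset\C^n$:
\begin{enumerate}
\item if $w(X)\leq\min b$ and $\vol X\leq\vol P(b)$, then $X$ embeds symplectically in $C'P(b)$;
\item if $\min a\leq\square(X)$ and $\vol P(a)\leq\vol X$, then $P(a)$ embeds symplectically in $C'X$.
\end{enumerate}
\end{corollary}

In all three statements the hypotheses are necessary for an embedding with constant $1$; for part (2) of the corollary this is a theorem of Gutt and Hutchings \cite{gh}. As an example, the corollary shows that each of the domains $P(1,\dots,1)$ and $E(1,n,\dots,n)$ embeds in a bounded multiple of the other.

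The new ingredient is a way of making one catalyst act on arbitrarily many factors simultaneously (Theorem \ref{wrap}). We wrap $k$ long strips around $k$ annuli, which produces exponentially many overlapping sheets. We then push the sheets apart in $k$ further factors, by oscillations whose phases are given by a generic linear map. After this only pairs of sheets can come close together, and one disk is enough to separate the pairs. Wrapping goes back to Traynor \cite{traynor}, and the use of an extra disk to lift one sheet over another is the mechanism of symplectic folding \cite{lm,schlenk} and of \cite{guth}. We use Guth's theorem itself only for $n\leq5$.

\section{Notation}

We give $\C^n$ its standard symplectic form and put $\mu_i=\pi|z_i|^2$, so that
$$
E(a)=\Big\{\sum_i\mu_i/a_i<1\Big\},\qquad P(a)=\{\mu_i<a_i\text{ for all }i\}.
$$
The $a_i$ are the \emph{axes} of $E(a)$ and the \emph{sides} of $P(a)$; their order is immaterial. With $|a|=\prod_i a_i$ we have $\vol P(a)=|a|$ and $\vol E(a)=|a|/n!$. The disk of area $c$ is $D(c)$, and $\lambda X=\{\sqrt\lambda\,z:z\in X\}$ for $X\subset\C^n$. We write $X\into Y$ if there is a symplectic embedding, and $X\preceq Y$ if $X\into\lambda Y$ for all $\lambda>1$. Both relations are transitive.

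For an open set $\Omega\subset\R^k$ and positive numbers $s=(s_1,\dots,s_k)$, let
$$
R(\Omega,s)=\{(q,p)\in\Omega\times\R^k:0<p_i<s_i\text{ for all }i\},
$$
with the form $\sum dq_i\wedge dp_i$. An open rectangle is symplectomorphic to the disk of the same area (see \cite[Chapter 3]{schlenk}), so $R((0,1)^k,s)\cong P(s)$. Polar coordinates embed the annulus $\R/\Z\times(u,v)$ in $D(v-u)$. We write $\|t\|$ for the distance from $t\in\R$ to $\Z$.

We quote two theorems. By nonsqueezing \cite{gromov}, $P(a)\into P(b)$ implies $\min a\leq\min b$. By \cite[Theorem 1]{guth}, there is an integer $\Gamma\geq2$, fixed from now on, such that for $n\leq5$
\begin{equation}\label{guth}
\min a\leq\min b\ \text{ and }\ |a|\leq|b|\quad\Longrightarrow\quad P(a)\into\Gamma P(b).
\end{equation}
A \emph{constant} is an absolute constant unless a dependence is indicated.

\section{Separating Exponentially Many Sheets}

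Everything else in the paper rests on the following construction. The point is that $M$ does not depend on $k$.

\begin{theorem}\label{wrap}
For each $A\geq2$ there is a number $M=M(A)\geq1$ with the following property. Let $\Omega,\Omega'\subset\R^k$ be nonempty open sets, and suppose that $\Omega-\Omega$ contains at most $A^k$ points of $\Z^k$. Then for all positive $c$, $s_1,\dots,s_k$ and $t_1,\dots,t_k$,
\begin{multline*}
D(c)\times R(\Omega,s)\times R(\Omega',t)\\
\into\ D(2c)\times P(s_1+Mc,\dots,s_k+Mc)\times R(\Omega',Mt).
\end{multline*}
\end{theorem}

We need two lemmas. In both of them $U=(\Omega-\Omega)\cap\Z^k$, a symmetric set containing $0$, and $\delta=\frac14(2A^2)^{-10}$. The first is a version of the Gilbert--Varshamov argument for linear codes \cite{varshamov}.

\begin{lemma}\label{matrix}
There is a $k\times k$ matrix $h$ with entries in $[0,1]$ such that, for any distinct $u,v\in U$, the inequality $\|(hu-hv)_i\|\geq\delta$ holds for at least $9k/10$ indices $i$.
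\end{lemma}

\begin{proof}
Choose the entries independently and uniformly in $[0,1]$. Since $u-v$ is a nonzero integer vector, the $k$ numbers $(hu-hv)_i$ are independent and uniformly distributed modulo $1$. The probability that the inequality fails at every index in a given set of more than $k/10$ indices is therefore at most $(2\delta)^{k/10}$. There are at most $2^k$ sets and $A^{2k}$ pairs, and $2^kA^{2k}(2\delta)^{k/10}<1$.
\end{proof}

\begin{lemma}\label{color}
Let $h$ be as in Lemma \ref{matrix}. There are a number $L$, depending only on $A$, and a smooth function $\chi:\R^k\to[0,1]$ with $|\partial_i\chi|\leq L/k$ for all $i$, such that the following holds. If $u\in U\setminus\{0\}$ and $\xi\in\R^k$ satisfy $\|2\xi_i+(hu)_i\|\leq\delta/4$ for at least $9k/10$ indices $i$, then
$$
|\chi(\xi+hu)-\chi(\xi)|=1.
$$
\end{lemma}

\begin{proof}
Fix a smooth $\kappa:\R/\Z\to[0,1]$ with $\kappa(t)=1$ for $\|t\|\leq\delta/4$ and $\kappa(t)=0$ for $\|t\|\geq\delta/2$. For $u\in U$ set
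$$
B_u(\xi)=\frac1k\sum_{i=1}^k\kappa\big(2\xi_i+(hu)_i\big).
$$
If the $i$-th summands of $B_u(\xi)$ and $B_v(\xi)$ are both nonzero, then $\|(hu-hv)_i\|<\delta$. By the choice of $h$,
\begin{equation}\label{exclusive}
B_u+B_v\leq 11/10\qquad\text{for }u\neq v.
\end{equation}
Fix a smooth $\eta:\R\to[0,1]$ that is $0$ on $(-\infty,3/5]$ and $1$ on $[9/10,\infty)$. Let $U_+$ consist of one element from each pair $\{u,-u\}\subset U\setminus\{0\}$, and put
$$
\chi=\sum_{u\in U_+}\eta\circ B_u .
$$
By (\ref{exclusive}) the summands have disjoint supports. Thus $0\leq\chi\leq1$, and the derivative bound holds with $L=2\max|\eta'|\max|\kappa'|$.

For $u$ and $\xi$ as in the statement we have $B_{-u}(\xi+hu)=B_u(\xi)\geq9/10$. Using (\ref{exclusive}) again, $\chi(\xi)$ is $1$ if $u\in U_+$ and $0$ otherwise, while $\chi(\xi+hu)$ is $1$ if $-u\in U_+$ and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wrap}]
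After dividing the symplectic form by $c$ we may assume that $c=1$. Identify $D(1)$ with the square $(0,1)^2$, with coordinates $(x,\theta)$, and use coordinates $(q,p)$ on $R(\Omega,s)$ and $(\psi,\rho)$ on $R(\Omega',t)$. The symplectic change $(\psi_i,\rho_i)\mapsto(kt_i\psi_i,\rho_i/(kt_i))$, made in both source and target, only replaces $\Omega'$ by another open set and makes every $t_i$ equal to $1/k$.

Let $h$, $\chi$ and $L$ be as in the lemmas, and let $M_0=(1+2L)/(2\delta^2)$. Define
$$
F(x,\xi)=x\chi(\xi)+\frac{M_0}{2\pi k}\sum_{i=1}^k\sin 2\pi\xi_i,
\qquad S(x,q,\psi)=F(x,\psi+hq),
$$
and
$$
\Phi(x,\theta;\,q,p;\,\psi,\rho)=
\big(x,\ \theta+\partial_xS;\ \ q\bmod\Z^k,\ p+\partial_qS;\ \ \psi,\ \rho+\partial_\psi S\big).
$$
This is translation along the fibers of a cotangent bundle by $dS$, followed by a covering map, so it is a symplectic immersion.

We first bound the image. Put $M_1=M_0+L$. For $0<x<1$ we have $|\partial_{\xi_i}F|\leq M_1/k$. Since the entries of $h$ lie in $[0,1]$, it follows that
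$$
0\leq\partial_xS\leq1,\qquad|\partial_{q_j}S|\leq M_1,\qquad|\partial_{\psi_i}S|\leq M_1/k .
$$
So the image lies in the product of the rectangle $(0,1)\times(0,2)$, the annuli $\R/\Z\times(-M_1,s_j+M_1)$, and the set $\Omega'\times(-M_1/k,(1+M_1)/k)^k$. This product embeds in the required target if we take $M=2M_1+1$.

It remains to see that $\Phi$ is injective. Suppose that $(x,\theta;q,p;\psi,\rho)$ and $(x',\theta';q',p';\psi',\rho')$ have the same image. Then $x'=x$, $\psi'=\psi$ and $q'=q+u$ for some $u\in U$. If $u=0$ the two points coincide, so assume that $u\neq0$, and set $\xi=\psi+hq$. Comparing the last coordinates gives
$$
|\partial_{\xi_i}F(x,\xi+hu)-\partial_{\xi_i}F(x,\xi)|=|\rho_i-\rho_i'|<1/k,
$$
and hence
$$
M_0\,\big|\cos2\pi(\xi_i+(hu)_i)-\cos2\pi\xi_i\big|\leq1+2L .
$$
The difference of cosines has absolute value
$$
2\,\big|\sin\pi(2\xi_i+(hu)_i)\big|\,\big|\sin\pi(hu)_i\big|\ \geq\ 8\,\|2\xi_i+(hu)_i\|\,\|(hu)_i\| .
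$$
By Lemma \ref{matrix} with $v=0$, we have $\|(hu)_i\|\geq\delta$ for at least $9k/10$ indices. For these indices
$$
\|2\xi_i+(hu)_i\|\leq\frac{1+2L}{8M_0\delta}=\frac\delta4 .
$$
Lemma \ref{color} now gives $|\chi(\xi+hu)-\chi(\xi)|=1$. But $\theta+\chi(\xi)=\theta'+\chi(\xi+hu)$ and $|\theta-\theta'|<1$, a contradiction.
\end{proof}

Taking $\Omega=(0,A)^k$ and $\Omega'=(0,1)^k$ gives a statement about polydisks.

\begin{corollary}\label{shrink}
Let $A$ be a positive integer and let $M=M(2A)$. For every $k$,
$$
P(c,\underbrace{As,\dots,As}_{k},t_1,\dots,t_k)\into
P(2c,\underbrace{s+Mc,\dots,s+Mc}_{k},Mt_1,\dots,Mt_k).
$$
\end{corollary}

\section{Polydisks with Many Short Sides}

To prove Theorem \ref{polydisks} we move almost all the volume of $P(a)$ into one factor and then hand it out again. Call $|b|/|a|$ the \emph{cost} of an embedding $P(a)\into P(b)$. Costs multiply under products and compositions, and we can afford a total cost that is exponential in $n$.

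A special case of (\ref{guth}) will be used repeatedly. If $0\leq j\leq3$ and $x_1,\dots,x_j,y\geq s$, then
\begin{equation}\label{move}
P(s,x_1,\dots,x_j,y)\into P\big(\Gamma s,\dots,\Gamma s,\ \Gamma y\,x_1\cdots x_j/s^j\big),
\end{equation}
with $j+1$ sides $\Gamma s$ on the right, at cost $\Gamma^{j+2}$. This increases the number of short sides but lengthens them, and Corollary \ref{shrink} will undo the lengthening.

\begin{proposition}\label{many}
There are constants $\Lambda,V\geq1$ with the following property. If $k$ is a power of $2$, then a polydisk with $2k+1$ sides, the least of which is $c$, embeds at cost at most $V^k$ in a polydisk having $k$ sides equal to $\Lambda c$.
\end{proposition}

\begin{proof}
Let $A=2\Gamma^2$, let $M=M(2A)$, and set
$$
\Lambda=2M\Gamma,\qquad V=(2\Gamma^4\Lambda^2M)^2 .
$$
For $k=1$ we enlarge the least side by the factor $\Lambda$. Let $k\geq2$, and assume the result for $k/2$.

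First apply (\ref{move}), with $j=1$ and $s=c$, to the least side and two others, and enlarge each remaining side by $\Gamma$. The cost is $\Gamma^{2k+1}$. Now two sides equal $\Gamma c$ and no side is smaller. We hold one of these two in reserve.

Next apply the induction hypothesis to the other side $\Gamma c$ together with $k$ further unreserved sides. At cost at most $V^{k/2}$, this produces $k/2$ sides equal to $\Lambda\Gamma c$. By nonsqueezing, all sides are still at least $\Gamma c$. Enlarge the other $3k/2$ unreserved sides by $\Lambda$, at cost $\Lambda^{3k/2}$, so that they are at least $\Lambda\Gamma c$.

Assign disjoint pairs of these $3k/2$ sides to the $k/2$ sides just produced, and apply (\ref{move}) with $j=1$ and $s=\Lambda\Gamma c$ to each triple. The cost is $\Gamma^{3k/2}$. We now have the reserved side $\Gamma c$, then $k$ sides equal to $\Lambda\Gamma^2c=A\cdot\Lambda c/2$, and $k$ other sides.

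Finally apply Corollary \ref{shrink}, with the reserved side in the first position. The $k$ equal sides become $\Lambda c/2+M\Gamma c=\Lambda c$, and the cost is at most $2M^k$. The total cost is at most
$$
V^{k/2}\cdot\Gamma^{7k/2+1}\Lambda^{3k/2}\cdot2M^k\leq V^{k/2}(2\Gamma^4\Lambda^2M)^k=V^k .\qedhere
$$
\end{proof}

Handing the volume out again needs only the case $n=2$ of (\ref{guth}).

\begin{lemma}\label{distribute}
Suppose that $b_1\leq\dots\leq b_n$, that $a_i\leq b_i$ for $i<n$, and that $|a|\leq|b|$. Then $P(a)\into\Gamma^2P(b)$.
\end{lemma}

\begin{proof}
Put $T_i=\Gamma b_n\prod_{j=i}^{n-1}(b_j/a_j)$. Then $T_1\geq a_n$ and $T_1\geq\dots\geq T_n=\Gamma b_n$. Begin by enlarging $a_n$ to $T_1$. For $i<n$ the pairs $(a_i,T_i)$ and $(\Gamma b_i,T_{i+1}/\Gamma)$ have the same product, and both entries of the second are at least $a_i$. By (\ref{guth}) we may therefore replace the sides $(a_i,T_i)$ by $(\Gamma^2b_i,T_{i+1})$. Doing so for $i=1,\dots,n-1$ leads to $P(\Gamma^2b_1,\dots,\Gamma^2b_{n-1},\Gamma b_n)$.
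\end{proof}

\begin{proof}[Proof of Theorem \ref{polydisks}]
By (\ref{guth}) we may assume that $n\geq6$. Let $c=\min a$, and let $k$ be the largest power of $2$ with $2k+1\leq n$, so that $n\leq4k$. Apply Proposition \ref{many} to the side $c$ and $2k$ others, obtaining $k$ sides equal to $s=\Lambda c$. The other $n-k$ sides are at least $c$ by nonsqueezing, and we enlarge them by $\Lambda$.

Call one of these $n-k$ sides $y$, and divide the rest into $k$ groups of at most three, some possibly empty. For each group in turn, apply (\ref{move}) to one of the $k$ sides $s$, that group, and the current value of $y$, which only increases. We arrive at a polydisk
$$
P(\Gamma\Lambda c,\dots,\Gamma\Lambda c,T),
$$
at a total cost of at most $V^k\Lambda^n\Gamma^{5k}\leq K^n$, where $K=V\Lambda\Gamma^5$. Its first $n-1$ sides are at most $K\min b$, and its volume is at most $|Kb|$. By Lemma \ref{distribute} it embeds in $\Gamma^2KP(b)$.
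\end{proof}

\subsection{The Best Constant}
We have not tried to optimize $C_1$, and the value given by the proof is very large. In the other direction, Hind and Kerman \cite{hk} proved that for $\lambda<2$ and large $S$ there is no symplectic embedding of $P(1,S,S)$ in $P(\lambda,\lambda)\times\C$. Taking $b=(1,1,S^2)$ shows that $C_1\geq2$. We do not know the optimal constant in either Theorem \ref{ellipsoids} or Theorem \ref{polydisks}.

\section{An Embedding Theorem for Ellipsoids}

An ellipsoid fills only the fraction $1/n!$ of its circumscribed polydisk, so Theorem \ref{ellipsoids} does not follow directly from Theorem \ref{polydisks}. We recover this factor by a second application of Theorem \ref{wrap}, in which $\Omega$ is a simplex.

Part (1) of the next lemma is the suspension theorem of Buse and Hind \cite{bh}, and part (2) is a form of a construction of Traynor \cite{traynor}. We give a common proof, by a patching argument of the kind used in \cite{pv}.

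\begin{lemma}\label{standard}
Let $a,b,s\in\R_{>0}^m$.
\begin{enumerate}
\item If $E(a)\preceq E(b)$, then $E(a,d)\preceq E(b,d)$ for every list $d$ of further axes.
\item $E(a)\into R(\Omega,s)$, where $\Omega=\{q\in\R^m_{>0}:\sum_i q_is_i/a_i<2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H=\sum\mu_i/a_i$. Let $G$ be a continuous function on a symplectic $2m$-manifold $W$, and let $f_t:tE(a)\to\{G<t\}$, for $t>0$, be a smooth family of symplectic embeddings. We claim that for each $\epsilon>0$ there is a symplectic embedding $f:E(a)\to W$ with $G\circ f<H+\epsilon$.

Let $t_j=j\epsilon/2$ and $K_j=\{H\leq t_{j-1}\}$, and choose $N\geq3$ with $t_{N-1}\geq1$. For $2\leq j<N$, the maps $f_t$ with $t_j\leq t\leq t_{j+1}$ restrict to an isotopy of the simply connected set $t_jE(a)$ inside $\{G<t_{j+1}\}$. This isotopy is generated by a Hamiltonian. Cutting it off, we get a symplectomorphism $g_j$ of $W$, supported in $\{G<t_{j+1}\}$, with $g_j\circ f_{t_{j+1}}=f_{t_j}$ on $K_j$. Set
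$$
f=g_2\circ\dots\circ g_{N-1}\circ f_{t_N}.
$$
On $K_j$ this map equals $g_2\circ\dots\circ g_{j-1}\circ f_{t_j}$, so $f(K_j)\subset\{G<t_j\}$. If $j\geq2$ is minimal with $z\in K_j$, then $t_j\leq H(z)+\epsilon$. This proves the claim.

For (1), let $\lambda>1$ and let $\varphi$ embed $E(a)$ in $\lambda E(b)$. Take $W=\C^m$, $G=\sum\mu_i/(\lambda b_i)$ and $f_t(z)=\sqrt t\,\varphi(z/\sqrt t)$. Then $f\times{\rm id}$ embeds $E(a,d)$ in $(1+\epsilon)\lambda E(b,d)$.

For (2), treat one factor at a time. Let $(q,p)$ be a symplectomorphism from $D(a_i)$ to $(0,a_i/s_i)\times(0,s_i)$. Take $W=(0,\infty)\times(0,s_i)$, $G=q_is_i/a_i$, $\epsilon=1/m$, and $f_t(z)=(t\,q(z/\sqrt t),\,p(z/\sqrt t))$. The claim gives an embedding of $D(a_i)$ with $q_is_i/a_i<\mu_i/a_i+1/m$. The product of these embeddings maps $E(a)$ into $R(\Omega,s)$.
\end{proof}

\begin{proposition}\label{box}
There is a constant $C_2\geq1$ such that $E(a)\into C_2P(\tilde a)$ for all $n$ and all $a\in\R^n_{>0}$, where $\tilde a_i=\max(\min a,\ a_i/n)$.
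\end{proposition}

\begin{proof}
Since $E(a)\subset nP(\tilde a)$, we may assume that $n\geq5$. Let $c=\min a$, which is also $\min\tilde a$. Write $n=2k+3$ or $n=2k+4$; in both cases $n\leq6k$. Split the axes as $a=(a^0,a',a'')$, where $a'$ and $a''$ have length $k$ and $a^0$ contains $c$, and split $\tilde a$ in the same way. Then
$$
E(a)\subset P(a^0)\times E(a')\times E(a'').
$$
By (\ref{move}) with $j=1$, the first factor embeds in a polydisk with two sides equal to $\Gamma c$ and with volume $\Gamma^3|a^0|\leq\Gamma^3n^4|\tilde a^0|$. Since $\tilde a_i/a_i\geq1/n$, Lemma \ref{standard}(2) embeds the other two factors in $R(\Delta,\tilde a')$ and $R(\Delta,\tilde a'')$, where
$$
\Delta=\Big\{q\in\R^k_{>0}:\sum_i q_i<2n\Big\}.
$$
An integer point $u$ of $\Delta-\Delta$ satisfies $\sum|u_i|<4n$, so the number of such points is at most
$$
2^k\binom{4n+k}{k}\leq2^{4n+2k}\leq2^{26k}.
$$

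Let $M=M(2^{26})$. We apply Theorem \ref{wrap} once with each of the two sides $\Gamma c$, using $c\leq\tilde a_i$ to simplify the targets. The first application gives
$$
D(\Gamma c)\times R(\Delta,\tilde a')\times R(\Delta,\tilde a'')\into
D(2\Gamma c)\times P(2M\Gamma\tilde a')\times R(\Delta,M\tilde a'').
$$
The second, with $\Omega=\Delta$ and $\Omega'=(0,1)^k$, gives
$$
D(\Gamma c)\times R(\Delta,M\tilde a'')\times P(2M\Gamma\tilde a')\into
D(2\Gamma c)\times P(2M\Gamma\tilde a'')\times P(2M^2\Gamma\tilde a').
$$
Thus $E(a)$ embeds in a polydisk that has a side $2\Gamma c$ and has volume at most $4\Gamma^3n^4(2M^2\Gamma)^{2k}|\tilde a|$. This volume is at most $K^n|\tilde a|$ for a suitable constant $K\geq2\Gamma$, and Theorem \ref{polydisks} embeds the polydisk in $C_1KP(\tilde a)$.
\end{proof}

The next lemma describes what a single short axis can do inside an ellipsoid.

\begin{lemma}\label{group}
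There is a constant $C_3\geq1$ with the following property. Suppose that $c\leq T$, that $c\leq\beta_i\leq\alpha_i$ for $1\leq i\leq m$, and that $\sum_i1/\beta_i\leq3/c$. Then
$$
E(c,\alpha_1,\dots,\alpha_m,T)\into C_3E(c,\beta_1,\dots,\beta_m,T'),
\qquad T'=T\prod_i\frac{\alpha_i}{\beta_i}.
$$
\end{lemma}

\begin{proof}
Let $\sigma_i=\max(c,\beta_i/(m+2))$, so that $\max(c,\alpha_i/(m+2))\leq\sigma_i\alpha_i/\beta_i$. Proposition \ref{box} and Theorem \ref{polydisks} give
$$
E(c,\alpha,T)\into C_2P\Big(c,\frac{\sigma_1\alpha_1}{\beta_1},\dots,\frac{\sigma_m\alpha_m}{\beta_m},T\Big)\into C_1C_2P(c,\sigma,T').
$$
Since $\sum\sigma_i/\beta_i\leq c\sum1/\beta_i+1\leq4$, we have $P(c,\sigma,T')\subset6E(c,\beta,T')$.
\end{proof}

The Ekeland--Hofer inequalities guarantee that there are enough short axes to go around.

\begin{proof}[Proof of Theorem \ref{ellipsoids}]
We may assume that $n\geq2$ and that $a$ and $b$ are nondecreasing. The number of $k$ with $c_k(a)\leq t$ is $N_a(t)=\sum_i\lfloor t/a_i\rfloor$, so the hypothesis on the capacities says that $N_a(t)\geq N_b(t)$ for all $t>0$. Since $y/2\leq\lfloor y\rfloor\leq y$ for $y\geq1$, it follows that
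\begin{equation}\label{hall}
\sum_{b_i\leq t}\frac1{b_i}\ \leq\ \sum_{a_j\leq t}\frac2{a_j}\qquad\text{for all }t>0.
\end{equation}

Divide $\{1,\dots,n-1\}$ into consecutive nonempty intervals $I_1,\dots,I_r$, ending $I_j$ as soon as $\sum_{i\in I_j}1/b_i\geq2/a_j$ or the index $n-1$ is reached. Let $i_j$ be the first element of $I_j$. We claim that $a_j\leq b_{i_j}$. Otherwise, with $t=b_{i_j}$, we would have
$$
\sum_{a_l\leq t}\frac2{a_l}\leq\sum_{l<j}\frac2{a_l}\leq\sum_{i<i_j}\frac1{b_i}<\sum_{b_i\leq t}\frac1{b_i},
$$
contrary to (\ref{hall}). Thus $a_j\leq b_i$ for all $i\in I_j$. The sum $\sum_{i\in I_j}1/b_i$ without its last term is less than $2/a_j$, so the whole sum is less than $3/a_j$.

Since $r\leq n-1$, we can rearrange $a_1,\dots,a_{n-1}$ as $\alpha_1,\dots,\alpha_{n-1}$ in such a way that $\alpha_{i_j}=a_j$ for $1\leq j\leq r$. Let $J_j=\{i\in I_j:\alpha_i>b_i\}$, and note that $i_j\notin J_j$. For $j=1,\dots,r$ in turn, apply Lemma \ref{group} with $c=\alpha_{i_j}$, with the axes $\alpha_i$ and the numbers $\beta_i=b_i$ for $i\in J_j$, and with $T$ the current last axis. This axis starts at $a_n$ and never decreases, so $T\geq c$. By Lemma \ref{standard}(1), the axes not involved in a step may be left unchanged.

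The $j$-th step multiplies the product of the axes by $C_3^{\#J_j+2}\leq C_3^{2\#I_j}$, and each axis other than the last takes part in at most one step. We obtain $E(a)\preceq E(a')$, where
$$
a_i'\leq C_3b_i\quad(i<n),\qquad|a'|\leq C_3^{2n}|a|\leq|C_3^2b| .
$$

In $\C^2$ we have $E(x,y)\subset P(x,y)\subset2E(x,y)$, so (\ref{guth}) holds for four-dimensional ellipsoids with $2\Gamma$ in place of $\Gamma$. By Lemma \ref{standard}(1) it can be applied to any two axes of a larger ellipsoid. The proof of Lemma \ref{distribute} used nothing else, so that lemma holds for ellipsoids, with the relation $\preceq$ and the constant $4\Gamma^2$. Applied to $a'$ and $C_3^2b$, it gives $E(a')\preceq4\Gamma^2C_3^2E(b)$. We may take $C=8\Gamma^2C_3^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toric}]
The volume of $X$ is the Lebesgue measure of $\Omega$. Choose $x\in\overline\Omega$ with $|x|$ maximal. Then $P(x)\subset X$. By convexity, differentiating $\log|x|$ along segments in $\overline\Omega$ shows that $\sum\mu_i/x_i\leq n$ on $\overline\Omega$. Hence
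$$
|x|\leq\vol X\leq\frac{n^n}{n!}|x|\leq e^n|x| .
$$

For (2), let $y_i=(x_i+\square(X))/2$. Then $y\in\overline\Omega$, so $P(y)\subset X$. We have $\min(2ey)\geq\square(X)\geq\min a$ and $|2ey|\geq e^n|x|\geq|a|$, and Theorem \ref{polydisks} gives $P(a)\into2eC_1X$.

For (1), assume that $b_1=\min b$ and that $w=w(X)$ is the intercept on the first axis. Then $w\leq nx_1$, and $\mu_1\leq w$ on $\Omega$. It follows that $X\subset3E(a)$, where $a=(w,nx_2,\dots,nx_n)$, and that $|a|\leq n^n|x|\leq n^n|b|$. Let
$$
\beta=(2b_1,2nb_2,\dots,2nb_n).
$$
Then $|\beta|=2^nn^{n-1}|b|\geq|a|$. Also $\sum1/\beta_i\leq1/b_1\leq1/w$, so $N_\beta(t)\leq\lfloor t/w\rfloor\leq N_a(t)$ for all $t$. Theorem \ref{ellipsoids} gives $E(a)\into CE(\beta)$. Since $\tilde\beta=2b$, Proposition \ref{box} gives $E(\beta)\into2C_2P(b)$.
\end{proof}

\end{document}
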